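\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[height=9in,width=6.6in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\tR}{\widetilde R}
\newcommand{\tS}{\widetilde\Sigma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\numberwithin{equation}{section}

\title[Hyperbolicity of the cuboid surface]{Logarithmic differentials on ruled surfaces and their application to the hyperbolicity of the perfect cuboid surface}
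\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inequality for five sections of a ruled surface, in terms of the genus of the base and the orders to which the sections touch. We apply it to show that the surface of perfect cuboids is algebraically hyperbolic away from its $92$ known curves of genus at most $1$: any other curve, however singular, has degree at most $60(g-1)$, where $g$ is its geometric genus. The cases $g=0,1$ recover the classification proposed by Stoll and Testa and recently announced by Sato.

We also prove an $abc$-type theorem for the seven subset sums of three polynomials. Apart from thirteen explicit linear degeneracies, the number of simple roots of these sums grows linearly with the degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^n$ be a complex surface and let $B\subset X$ be a curve. We say that $X$ is \emph{algebraically hyperbolic away from $B$} if some $\epsilon>0$ satisfies $2g-2\geq\epsilon\deg C$ for all integral curves $C\not\subset B$, where $g$ is the geometric genus of $C$. All curves of genus $0$ or $1$ then lie in $B$. In particular they are finite in number, which is the property that Bruin, Thomas and V\'arilly-Alvarado~\cite{BTV} call \emph{algebraic quasi-hyperbolicity}.

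Finiteness is by now well understood. Bogomolov~\cite{Bog} proved it for surfaces of general type with $c_1^2>c_2$, and \cite{BTV} extends the reach of his symmetric differentials to many surfaces with nodes. Very recently Guo, Hou and Xie~\cite{GHX} deduced it for all surfaces of general type from a geometric Vojta inequality announced by OpenAI. Finding $B$ and a usable $\epsilon$ for a given surface is a different problem.

The standard test case is the surface $X\subset\PP^6$ that relates the edges $x_i$, the face diagonals $y_i$ and the long diagonal $z$ of a rectangular box:
\begin{equation}\label{E:cuboid}
X:\quad y_1^2=x_2^2+x_3^2,\quad y_2^2=x_3^2+x_1^2,\quad y_3^2=x_1^2+x_2^2,\quad z^2=x_1^2+x_2^2+x_3^2.
\end{equation}
Its rational points with nonzero coordinates are the \emph{perfect cuboids}. It has $48$ nodes, and its minimal resolution is of general type with $c_1^2=16$ and $c_2=80$. Van Luijk~\cite{vL} found $32$ conics and $60$ genus $1$ curves on $X$. They are the components of
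\begin{equation}\label{E:B}
B:\quad x_1x_2x_3z\cdot y_1y_2y_3\cdot(y_1^4-y_2^4)(y_2^4-y_3^4)(y_3^4-y_1^4)=0;
\end{equation}
see \S\ref{ss:B}. Stoll and Testa~\cite{ST} classified the curves of degree at most $6$ on $X$ and asked whether $B$ contains every curve of genus at most $1$. By \cite[Theorem~1.2]{BTV}, any further rational curve has to meet at least seven nodes. A recent preprint of Sato answers the question affirmatively; see the account in \cite[\S1]{Asi}.

For higher genus, the numerical degree bounds in the literature restrict the behaviour of the curve. Freitag and Salvati Manni~\cite[Theorem~3.1]{FSM} prove $\deg C\leq176+16g$ for unibranch curves, and Garc\'ia-Fritz and Urz\'ua~\cite{GFU} prove $\deg C\leq 4g+44$ for curves that are smooth at the nodes of $X$. The difficulty lies in curves with many branches through the nodes.

\subsection{Contributions to the study of curves on the cuboid surface}
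We prove a degree bound for curves of every genus on $X$, with no condition on their singularities, no additive term, and the smallest possible exceptional set. We do not look for differentials on $X$. Instead we attach to each curve three ruled surfaces, each carrying five sections, and construct one logarithmic $1$-form on each of them. The only substantial result we quote is the Bogomolov--Sommese vanishing theorem, and all computations can be done by hand.

\subsection{Set-up}
We work over $\C$. From now on $C$ is a smooth connected projective curve of genus $g$, and $\ord_P$ is the order of vanishing at $P\in C$. The letters $X$ and $B$ refer to \eqref{E:cuboid} and \eqref{E:B}. We write $\dlog f=df/f$, and $\equiv$ for numerical equivalence of $\Q$-divisors.

\subsection{Explicit degree bounds}

\begin{theorem}\label{T:cuboid}
Let $\nu\colon C\to X$ be a nonconstant morphism whose image is not contained in $B$. Then
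\[
\deg\nu^*\calO_X(1)\leq 60\,(g-1).
\]
Thus $X$ is algebraically hyperbolic away from $B$, with $\epsilon=1/30$.
\end{theorem}

In arithmetic language, a nonconstant perfect cuboid over a function field of genus $g$ either lies on $B$ or has height at most $60(g-1)$.

\begin{remark}
Theorem~\ref{T:cuboid} forces $g\geq2$, so it contains the classification of the curves of genus $0$ and $1$. Priority for that statement belongs to Sato. We know Sato's preprint only through \cite{Asi}, and the work of OpenAI only through \cite{GHX}, so we cannot compare methods; neither is used here. We do not claim that $60$ is optimal. The theorem does not decide whether a perfect cuboid exists over $\Q$, and we have no analogue of it for Barth's sextic, the other surface studied in detail in \cite{BTV}.
\end{remark}

A curve on $X$ gives three sections $x_1^2,x_2^2,x_3^2$ of a line bundle whose seven subset sums are all squares. At the cost of a factor $2$, our argument applies to arbitrary triples and measures how far they are from having this property.

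\begin{theorem}\label{T:sums}
Let $f_1,f_2,f_3$ be sections, without a common zero, of a line bundle $\calL$ of degree $e>0$ on $C$. Put $f_0=f_1+f_2+f_3$ and $s_i=f_0-f_i$ for $i=1,2,3$, and suppose that
\begin{equation}\label{E:nondeg}
f_0f_1f_2f_3\cdot s_1s_2s_3\cdot(s_1^2-s_2^2)(s_2^2-s_3^2)(s_3^2-s_1^2)\neq0.
\end{equation}
Let $S\subset C$ be the set of points at which at least one of $f_0,f_1,f_2,f_3,s_1,s_2,s_3$ has a simple zero. Then
\[
e\leq120\,(2g-2+\#S).
\]
\end{theorem}

For example, let $f_1,f_2,f_3\in\C[t]$ have no common root, have maximal degree $e>0$, and satisfy \eqref{E:nondeg}. Then at least $1+e/120$ complex numbers occur as a simple root of one of the seven sums. Even the case $g=0$, $S=\emptyset$ goes beyond the classification of rational curves on $X$, because it allows zeros of odd order.

\subsection{Five sections of a ruled surface}\label{ss:five}
Both theorems come from a general inequality. Let $\pi\colon R\to C$ be a $\PP^1$-bundle with distinct sections $\Sigma_0,\ldots,\Sigma_4$. We call the configuration \emph{admissible} if some two of the sections meet, but no three pass through one point. A \emph{contact point of type $ab$} is a point $Q\in\Sigma_a\cap\Sigma_b$, and its \emph{order} $k_Q$ is the local intersection number there. A fibre contains at most two contact points. Let $Z\subset C$ be the image of the set of contact points.

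Choose rational numbers $\mu_a\geq0$ and $\beta_{ab}=\beta_{ba}\geq0$, and put
\[
\theta=2-\sum_{a}\mu_a,\qquad \gamma_{ab}=\max(0,\,1-\mu_a-\mu_b-\beta_{ab}).
\]
For a contact point $Q$ of type $ab$ we write $\beta_Q=\beta_{ab}$, and likewise for other quantities indexed by pairs. For $P\in Z$ put
\[
\ell_P=\begin{cases}
\max(1,\,k_Q\beta_Q)&\text{if $Q$ is the only contact point over $P$,}\\
1+\max(k_Q\beta_Q,\,k_{Q'}\beta_{Q'})&\text{if there are two contact points $Q,Q'$ over $P$.}
\end{cases}
\]

\begin{theorem}\label{T:five}
For an admissible configuration and any choice of weights with $\theta>0$,
\[
2g-2+\sum_{P\in Z}\ell_P\ \geq\ \frac12\sum_a(2-\mu_a)\,\Sigma_a^2-\frac1{2\theta}\sum_{a<b}\gamma_{ab}^2\;\Sigma_a\cdot\Sigma_b.
\]
\end{theorem}

Example~\ref{Ex:sharp} shows that the factor $1/(2\theta)$ cannot be lowered.

\begin{remark}
The ingredients of the proof have precedents. Fitting a first order differential equation of low degree to several algebraic functions goes back to Osgood~\cite{Osg}. Vojta~\cite{Voj} and Tan~\cite{Tan} derive height inequalities from the cotangent sheaf of a fibred surface, and Yamanoi~\cite{Yam} uses families of pointed rational curves for the $abc$ problem with moving targets. Miyaoka~\cite{Miy} bounds degrees of curves by optimizing a quadratic expression in rational boundary weights.

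Our weights for the cuboid surface perturb the tuple $\frac14(1,2,1,1,3)$, which defines one of the ball quotients of Deligne and Mostow~\cite{DM}; see \cite{Ulu} for related orbifolds. At that tuple $\theta=0$, and the Arakelov inequality for the ball quotient gives only $2g-2\geq0$. The positive multiple of the degree comes from moving to $\theta>0$. This explains our choices, but ball quotients play no part in the proofs.
\end{remark}

\section{A logarithmic differential attached to five sections}\label{S:global}

Throughout this section and the next, we fix an admissible configuration and keep the notation of \S\ref{ss:five}. Let $\omega$ be the relative canonical bundle of $\pi$, let $F$ be the class of a fibre, and put $H=-\frac12c_1(\omega)$. Then $H^2=F^2=0$ and $H\cdot F=1$. With $\eta_a=\frac12\Sigma_a^2$ we have
\begin{equation}\label{E:eta}
\Sigma_a\equiv H+\eta_aF,\qquad\Sigma_a\cdot\Sigma_b=\eta_a+\eta_b.
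\end{equation}
Put $\Sigma=\Sigma_0+\cdots+\Sigma_4$. The line bundle $\omega^{2}(\Sigma)\equiv H+(\sum_a\eta_a)F$ has degree $1$ on the fibres. Hence $\calE=\pi_*(\omega^2(\Sigma))$ is locally free of rank $2$, and $\omega^2(\Sigma)$ is the tautological quotient on $R=\PP(\calE)$. Therefore
\begin{equation}\label{E:degE}
\deg\calE=c_1(\omega^2(\Sigma))^2=2\sum_a\eta_a.
\end{equation}

Near a point $P\in C$, choose a local parameter $t$ and a fibre coordinate $T$ such that no $\Sigma_a$ meets $T=\infty$. Then $\Sigma_a$ is given by $T=\xi_a$ with $\xi_a\in\calO_{C,P}$. The elements of the stalk $\calE_P$ are the quadratic differentials
\begin{equation}\label{E:q}
q=\frac{p(T)}{\prod_a(T-\xi_a)}\,dT^2=\sum_a\frac{\rho_a}{T-\xi_a}\,dT^2,\qquad p\in\calO_{C,P}[T],\quad\deg p\leq1,
\end{equation}
where $\rho_a=p(\xi_a)/\prod_{b\neq a}(\xi_a-\xi_b)$. Expanding at $T=\infty$ gives
\begin{equation}\label{E:moments}
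\sum_a\rho_a=\sum_a\rho_a\xi_a=\sum_a\rho_a\xi_a^2=0.
\end{equation}

If $\Sigma_a$ has no contact point over $P$, then $\rho_a$ is regular at $P$. Suppose instead that $Q$ is a contact point of type $ab$ over $P$. The function $h(T)=p(T)/\prod_{c\neq a,b}(T-\xi_c)$ is regular at $Q$, so
\begin{equation}\label{E:r}
r_Q:=(\xi_a-\xi_b)\rho_a=h(\xi_a)\qquad\text{and}\qquad\rho_a+\rho_b=\frac{h(\xi_a)-h(\xi_b)}{\xi_a-\xi_b}
\end{equation}
are regular at $P$.

The next lemma describes the Kodaira--Spencer map of the family of pointed fibres.

\begin{lemma}\label{L:kappa}
The formula $\kappa(q)=\sum_a\rho_a\,d\xi_a$ defines a nonzero homomorphism $\kappa\colon\calE\to\Omega^1_C(Z)$. The residue of $\kappa(q)$ at $P\in Z$ is $\sum_{Q\mapsto P}k_Q\,r_Q(P)$.
\end{lemma}

\begin{proof}
Let $U$ be another fibre coordinate, so that $T=\phi(t,U)$ is a M\"obius transformation in $U$. Let $\tilde\xi_a$ and $\tilde\rho_a$ be the quantities computed with $U$. Then
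\[
\tilde\rho_a=\rho_a\,\frac{\partial\phi}{\partial U}(t,\tilde\xi_a),\qquad
d\xi_a=\frac{\partial\phi}{\partial U}(t,\tilde\xi_a)\,d\tilde\xi_a+\frac{\partial\phi}{\partial t}(t,\tilde\xi_a)\,dt.
\]
As a function of $T$, the derivative $\partial\phi/\partial t$ is a polynomial of degree at most $2$. By \eqref{E:moments} it contributes nothing to the sum, so $\kappa(q)$ is a well-defined rational $1$-form.

A contact point $Q$ of type $ab$ contributes
\[
\rho_a\,d\xi_a+\rho_b\,d\xi_b=r_Q\dlog(\xi_a-\xi_b)+(\rho_a+\rho_b)\,d\xi_b.
\]
By \eqref{E:r}, this has at most a simple pole at $P$, with residue $k_Qr_Q(P)$. The terms from sections without a contact point over $P$ are regular.

Finally, $Z$ is nonempty. Over $P\in Z$ we can choose $p$ to be nonzero at one contact point and zero at the other, if there is one. Then $\kappa(q)$ has a nonzero residue.
\end{proof}

It follows that $\calM=\ker\kappa$ is a line bundle, and \eqref{E:degE} gives
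\begin{equation}\label{E:degM}
\deg\calM\geq2\sum_a\eta_a-(2g-2)-\#Z.
\end{equation}
For a local section $q$ of $\calM$, written as in \eqref{E:q}, consider the rational $1$-form
\[
\psi_q=\sum_a\rho_a\dlog(T-\xi_a)
\]
on $R$, where $d$ is now the full exterior derivative on the surface.

\begin{lemma}\label{L:lift}
Over $C-Z$, the rules $q\otimes\partial/\partial T\mapsto\psi_q$ glue to a nonzero homomorphism
\[
\Psi\colon\pi^*\calM\otimes\omega^{-1}\longrightarrow\Omega^1_R(\log\Sigma).
\]
\end{lemma}

\begin{proof}
Over $C-Z$ the $\rho_a$ are regular, so $\psi_q$ is a logarithmic form wherever $T$ is finite. In terms of $w=1/T$ we have
\[
\psi_q=\frac{p(T)}{\prod_a(T-\xi_a)}\,dT-\sum_a\frac{\rho_a\,d\xi_a}{T-\xi_a}=O(w^2)\,dw-w\,\kappa(q)+O(w^2)\,dt.
\]
Since $\kappa(q)=0$ and $\partial/\partial T=-w^2\,\partial/\partial w$, the homomorphism is also regular along $T=\infty$.

Its composition with $\Omega^1_R(\log\Sigma)\to\omega(\Sigma)$ is contraction of $q$ with a vertical vector field. This is nonzero and independent of the coordinate. Two local definitions therefore differ by a homomorphism to the kernel $\pi^*\Omega^1_C$. On each fibre that is a map $\calO_{\PP^1}(2)\to\calO_{\PP^1}$, so it vanishes.
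\end{proof}

\section{Local contributions of contact points}\label{S:local}

\subsection{Separating the sections}
At each contact point $Q$, blow up $k_Q$ times, always at the point where the strict transforms of the two sections meet. Let $\sigma\colon\tR\to R$ be the resulting morphism. The strict transforms $\tS_a$ are pairwise disjoint.

Over a contact point $Q$ of type $ab$ lies a chain of exceptional curves $G_{Q,1},\ldots,G_{Q,k_Q}$. The first meets the strict transform of the fibre, and the last meets $\tS_a$ and $\tS_b$. Along $G_{Q,i}$ the parameter $t$ vanishes to order $1$, while $T-\xi_a$ and $T-\xi_b$ vanish to order $i$. Thus the fibre $F_P$ of $\tR$ over $P\in Z$ is reduced. With $W_Q=\sum_i i\,G_{Q,i}$ we have
\begin{equation}\label{E:W}
\sigma^*\Sigma_a=\tS_a+\sum_{Q\in\Sigma_a}W_Q,\qquad W_Q^2=-k_Q.
\end{equation}
The second formula follows from the first by intersecting with $W_Q$. The divisor
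\[
\Delta=\sum_a\tS_a+\sum_{P\in Z}F_P
\]
has simple normal crossings. Put $\varepsilon_Q=1$ if $Q$ is the only contact point in its fibre, and $\varepsilon_Q=0$ otherwise.

\begin{proposition}\label{P:extend}
The map $\Psi$ extends to a nonzero homomorphism $\calN\to\Omega^1_{\tR}(\log\Delta)$, where
\[
\calN=\sigma^*(\pi^*\calM\otimes\omega^{-1})\otimes\calO_{\tR}\Big(\sum_Q\sum_{i=1}^{k_Q}(\varepsilon_Q-i)\,G_{Q,i}\Big).
\]
\end{proposition}

\begin{proof}
Both sheaves are locally free, so it suffices to check regularity at the generic point of each component $G$ of $F_P$, for $P\in Z$. Let $q$ generate $\calM_P$. Then $q\otimes\partial/\partial T$ generates $\sigma^*(\pi^*\calM\otimes\omega^{-1})$ at that generic point. Write $\ord_G$ for the order of a rational $1$-form as a section of $\Omega^1_{\tR}(\log\Delta)$. We must show that $\ord_G\psi_q\geq\varepsilon_Q-i$ for $G=G_{Q,i}$, and that $\ord_G\psi_q\geq0$ when $G$ is the strict transform of the fibre.

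Every nonzero rational function $f$ has $\ord_G(\dlog f)\geq0$. So a section without a contact point over $P$ contributes a term of nonnegative order to $\psi_q$.

For a contact point $Q$ of type $ab$, put $v=(\xi_a-\xi_b)/(T-\xi_b)$. Then $1-v=(T-\xi_a)/(T-\xi_b)$ and $\dlog(1-v)=-\frac{v}{1-v}\dlog v$. Hence
\[
\rho_a\dlog(T-\xi_a)+\rho_b\dlog(T-\xi_b)=-\frac{r_Q}{T-\xi_a}\dlog v+(\rho_a+\rho_b)\dlog(T-\xi_b).
\]
By \eqref{E:r}, the last term has nonnegative order along every $G$. The first term on the right has order at least $\ord_P(r_Q)-i$ along $G_{Q,i}$. It has nonnegative order along all other components of $F_P$, where $T-\xi_a$ is generically a unit.

It remains to see that $\ord_P(r_Q)\geq\varepsilon_Q$. If $Q$ is the only contact point over $P$, then Lemma~\ref{L:kappa} and $\kappa(q)=0$ give $k_Qr_Q(P)=0$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{T:five}}
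We use the following case of the Bogomolov--Sommese vanishing theorem \cite[Corollary~6.9]{EV}: \emph{if $\Delta$ is a simple normal crossings divisor on a smooth complex projective surface, then no big line bundle admits a nonzero homomorphism to $\Omega^1(\log\Delta)$.} By Proposition~\ref{P:extend}, the bundle $\calN$ is not big.

We keep the letters $H$ and $F$ for their pull-backs to $\tR$. Put $\alpha_{ab}=1-\mu_a-\mu_b$ and
\[
x=\deg\calM-\sum_a\mu_a\eta_a-\sum_{P\in Z}(\ell_P-1),
\]
and define
\[
L=\theta H+xF-\sum_Q\gamma_QW_Q,\qquad
V=\sum_{P\in Z}(\ell_P-1)F_P+\sum_{Q,i}\big(\varepsilon_Q-i(\alpha_Q-\gamma_Q)\big)G_{Q,i}.
\]
From \eqref{E:eta} and \eqref{E:W} we get
\[
c_1(\calN)\equiv L+V+\sum_a\mu_a\tS_a.
\]

The divisor $V$ is effective. Indeed, the strict transform of the fibre over $P$ has coefficient $\ell_P-1\geq0$. Since $\alpha_Q-\gamma_Q\leq\beta_Q$, the coefficient of $G_{Q,i}$ is at least $\ell_P-1+\varepsilon_Q-k_Q\beta_Q$. This is nonnegative in both cases of the definition of $\ell_P$.

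It follows that $L$ is not big. Neither is $-L$, because $F$ is nef and $L\cdot F=\theta>0$. By Riemann--Roch, one of $\pm L$ would be big if $L^2$ were positive. Therefore
\[
0\geq L^2=2\theta x-\sum_Q\gamma_Q^2k_Q=2\theta x-\sum_{a<b}\gamma_{ab}^2\;\Sigma_a\cdot\Sigma_b.
\]
On the other hand, \eqref{E:degM} gives
\[
x\geq\sum_a(2-\mu_a)\eta_a-(2g-2)-\sum_{P\in Z}\ell_P.
\]
The theorem follows by combining the last two inequalities. \qed

\section{Applications to perfect cuboids}\label{S:cuboid}

In this section $\calL$, $e$, $f_i$, $s_i$ and $S$ are as in Theorem~\ref{T:sums}. We call $f_0,f_1,f_2,f_3,s_1,s_2,s_3$ \emph{the seven sums}. At most two of $f_0,f_1,f_2,f_3$ vanish at any point, and $s_1,s_2,s_3$ have no common zero.

\subsection{Constructing the five sections}
Consider the following sections of $\calL^2$:
\begin{align*}
u_0&=0,&u_1&=s_1^2=(f_0-f_1)^2=(f_2+f_3)^2,\\
u_2&=(s_2+s_3)^2=(f_0+f_1)^2,&u_3&=(s_2-s_3)^2=(f_3-f_2)^2.
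\end{align*}
Their remaining differences are
\begin{equation}\label{E:diffs}
u_2-u_1=4f_0f_1,\qquad u_1-u_3=4f_2f_3,\qquad u_2-u_3=4s_2s_3.
\end{equation}
So for a curve on $X$, all six differences are squares. By \eqref{E:nondeg} the $u_a$ are distinct, and they do not all agree at any point of $C$.

For $a\in\{0,1,2,3\}$ and $P\in C$ put
\[
\tau_a(P)=\min\{\ord_P(u_b-u_c): b,c\neq a,\ b\neq c\},\qquad\tau_a=\sum_P\tau_a(P),\qquad\tau=\sum_{a=0}^3\tau_a.
\]
At each $P$, at most one of the $\tau_a(P)$ is positive.

\begin{lemma}\label{L:model}
There is an admissible configuration over $C$ whose local intersection numbers over $P\in C$ are
\[
(\Sigma_a\cdot\Sigma_4)_P=\tau_a(P),\qquad(\Sigma_a\cdot\Sigma_b)_P=\ord_P(u_a-u_b)-\sum_{c\neq a,b}\tau_c(P),
\]
where $a,b,c\in\{0,1,2,3\}$. Its self-intersection numbers are
\begin{equation}\label{E:selfint}
\Sigma_4^2=\tau-2e,\qquad\Sigma_a^2=2e-\tau+2\tau_a\quad(0\leq a\leq3).
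\end{equation}
\end{lemma}

\begin{proof}
Start with the projective completion of the total space of $\calL^2$. Let $\Sigma_a$ be the graph of $u_a$ for $a\leq3$, and let $\Sigma_4$ be the section at infinity. The local formulas hold at every $P$ where all $\tau_a(P)$ vanish.

Suppose that $n=\tau_a(P)>0$. Trivialize $\calL^2$ near $P$, with fibre coordinate $T$, and pick $b\in\{0,1,2,3\}$ with $b\neq a$. Reglue the $\PP^1$-bundle near $P$ using the coordinate $(T-u_b)/t^n$. The three sections other than $\Sigma_a$ and $\Sigma_4$ remain finite. The orders of their differences drop by $n$, so they no longer pass through one point. The section $\Sigma_a$ acquires a pole of order exactly $n$. It therefore meets $\Sigma_4$ to order $n$ and misses the other three over $P$. This gives the local formulas.

By \eqref{E:eta} we have $\Sigma_4^2=\Sigma_0\cdot\Sigma_4+\Sigma_1\cdot\Sigma_4-\Sigma_0\cdot\Sigma_1$ and $\Sigma_a^2=2\,\Sigma_a\cdot\Sigma_4-\Sigma_4^2$, which yields \eqref{E:selfint}. Some two sections meet, since either $\tau>0$ or $\Sigma_0\cdot\Sigma_1=2e>0$.
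\end{proof}

Write $[f,f']_P=\min(\ord_Pf,\ord_Pf')$. From the formulas for the $u_a$ and \eqref{E:diffs} we read off
\begin{equation}\label{E:taulocal}
\begin{gathered}
\tau_1(P)=2[s_2,s_3]_P,\qquad\tau_2(P)=2[f_2,f_3]_P,\qquad\tau_3(P)=2[f_0,f_1]_P,\\
\tau_0(P)=[f_0f_1,f_2f_3]_P=[f_0,f_2]_P+[f_0,f_3]_P+[f_1,f_2]_P+[f_1,f_3]_P.
\end{gathered}
\end{equation}
The last equality holds because at most two of the $f_i$ vanish at $P$. For $\{i,j,k\}=\{1,2,3\}$ put $n_i=\sum_P\big([f_0,f_i]_P+[f_j,f_k]_P\big)$. Then
\begin{equation}\label{E:tauglobal}
\tau_0=n_2+n_3,\qquad\tau_2+\tau_3=2n_1.
\end{equation}
For a curve on $X$, the numbers $n_i$ count its passages through the nodes, with multiplicity.

\subsection{Choosing the weights}\label{ss:weights}
Put $m_{ab}=4$ for the pairs $01$, $14$, $24$, $34$, and $m_{ab}=2$ for the other six pairs. Let $N\in\{72,144\}$. We take
\begin{equation}\label{E:weights}
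\begin{gathered}
(\mu_0,\ldots,\mu_4)=\tfrac14(1,2,1,1,3)-\tfrac1N(3,11,7,7,12),\\
\beta_{ab}=\frac1{m_{ab}},\qquad\beta_{a4}=\frac{72}{N}\cdot\frac1{m_{a4}}\qquad(0\leq a,b\leq3).
\end{gathered}
\end{equation}
All $\mu_a$ are positive, and $\theta=40/N$. For $P\in Z$ put $\lambda_P=\sum_{Q\mapsto P}k_Q/m_Q$.

\begin{lemma}\label{L:local}
For every $P\in Z$ we have $\ell_P\leq\lambda_P+1$. Moreover, $\ell_P\leq\lambda_P$ in each of the following cases:
\begin{enumerate}
\item[(a)] all seven sums have even order at $P$;
\item[(b)] $N=144$ and $P\notin S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We always have $\beta_Q\leq1/m_Q$. This gives the first claim. It also shows that $\ell_P\leq\lambda_P$ whenever every contact point over $P$ satisfies $k_Q\geq m_Q$.

In case (a), all differences $u_a-u_b$ have even order at $P$, and $\tau_0(P)$ is even. By \eqref{E:taulocal}, the numbers $\tau_1(P)$, $\tau_2(P)$, $\tau_3(P)$ are divisible by $4$, as is $\ord_P(u_1-u_0)$. Lemma~\ref{L:model} now shows that $m_Q$ divides $k_Q$ for every $Q$ over $P$.

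In case (b), each of the seven sums has order $0$ or at least $2$ at $P$. If all $\tau_a(P)$ vanish, then a contact point of type $ab$ has order $\ord_P(u_a-u_b)\geq m_{ab}$, and we are done.

Otherwise there is a contact point $Q$ of type $a4$, and $k_Q=\tau_a(P)\geq m_Q$ by \eqref{E:taulocal}. We may assume that there is a second contact point $Q'$. It has type $bc$ with $b,c\leq3$, and its order is even if the type is $01$. So $k_{Q'}/m_{Q'}\geq\frac12$. As $\beta_Q=1/(2m_Q)$, we obtain
\[
1+k_Q\beta_Q\leq\frac{k_Q}{m_Q}+\frac12\leq\lambda_P,\qquad1+k_{Q'}\beta_{Q'}\leq\frac{k_Q}{m_Q}+\frac{k_{Q'}}{m_{Q'}}=\lambda_P.\qedhere
\]
\end{proof}

\begin{proposition}\label{P:main}
Suppose either that $N=144$, or that $N=72$ and all seven sums have even order everywhere. Then
\[
e\leq\frac{5N}6\,(2g-2+\#S).
\]
\end{proposition}

\begin{proof}
Lemma~\ref{L:local} gives $\sum_P\ell_P\leq\#S+\sum_{a<b}(\Sigma_a\cdot\Sigma_b)/m_{ab}$. Substituting this into Theorem~\ref{T:five} and using \eqref{E:eta}, we find
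\begin{equation}\label{E:c}
2g-2+\#S\geq\frac12\sum_ac_a\Sigma_a^2,\qquad\text{where}\quad c_a=2-\mu_a-\sum_{b\neq a}\Big(\frac1{m_{ab}}+\frac{\gamma_{ab}^2}{2\theta}\Big).
\end{equation}
The coefficients are evaluated in Appendix~\ref{A:weights}:
\begin{equation}\label{E:cvalues}
80N\,(c_0,\ldots,c_4)=(-156,\ 684,\ 263,\ 263,\ 958).
\end{equation}
In particular $80N(c_0+c_1+c_2+c_3-c_4)=96$. By \eqref{E:selfint} and \eqref{E:tauglobal},
\begin{align*}
80N\,(2g-2+\#S)&\geq48(2e-\tau)-156\tau_0+684\tau_1+263(\tau_2+\tau_3)\\
&=96e-204\tau_0+636\tau_1+215(\tau_2+\tau_3)\\
&\geq96e+430n_1-204(n_2+n_3).
\end{align*}
The hypotheses, including \eqref{E:nondeg}, are symmetric in $f_1,f_2,f_3$. So the same inequality holds after permuting $n_1,n_2,n_3$ cyclically. Adding the three versions gives
\[
240N\,(2g-2+\#S)\geq288e+22(n_1+n_2+n_3)\geq288e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sums}]
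Take $N=144$ in Proposition~\ref{P:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cuboid}]
Let $d=\deg\nu^*\calO_X(1)>0$. Take $\calL=\nu^*\calO_X(2)$ and $f_i=\nu^*x_i^2$, so that $e=2d$. By \eqref{E:cuboid}, the sections $f_1,f_2,f_3$ have no common zero, and $f_0=\nu^*z^2$ and $s_i=\nu^*y_i^2$. Thus all seven sums have even order everywhere, and $S=\emptyset$. Condition \eqref{E:nondeg} says precisely that $\nu(C)\not\subset B$. Proposition~\ref{P:main} with $N=72$ gives $2d\leq60(2g-2)$.
\end{proof}

\subsection{The excluded curves}\label{ss:B}
For completeness we recall the components of $B$; see \cite{vL,ST}. Each row below gives a factor of \eqref{E:B} up to permutation of the indices, the linear relations it forces, and the equations that remain. The last column counts the curves obtained from all signs and permutations.
{\small
\[
\begin{array}{l|l|l|r}
\text{locus}&\text{linear relations}&\text{remaining equations}&\\
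\hline
x_1=0&y_2=\pm x_3,\ y_3=\pm x_2,\ z=\pm y_1&y_1^2=x_2^2+x_3^2&24\\
z=0&y_j=\pm ix_j\quad(j=1,2,3)&x_1^2+x_2^2+x_3^2=0&8\\
y_1=0&x_2=\pm ix_3,\ z=\pm x_1&y_2^2=x_1^2+x_3^2,\ y_3^2=x_1^2-x_3^2&12\\
y_2^2=y_3^2&x_3=\pm x_2,\ y_2=\pm y_3,\ y_1=\pm\sqrt2x_2&y_3^2=x_1^2+x_2^2,\ z^2=x_1^2+2x_2^2&24\\
y_2^2=-y_3^2&z=\pm ix_1,\ y_2=\pm iy_3,\ y_1=\pm i\sqrt2x_1&y_3^2=x_1^2+x_2^2,\ x_3^2=-2x_1^2-x_2^2&24
\end{array}
\]}%
The first two rows give $32$ conics. The last three give $60$ smooth intersections of two quadrics in $\PP^3$, which have genus $1$. Hence no component of $B$ can be omitted from Theorem~\ref{T:cuboid}.

\begin{example}\label{Ex:sharp}
Let $C\subset B$ be the genus $1$ curve given by $x_3=x_1$, $y_3=y_1$, $y_2=\sqrt2x_1$, and let $f_i=x_i^2$. Condition \eqref{E:nondeg} fails, but $u_0,\ldots,u_3$ are still distinct, which is all that Lemmas~\ref{L:model} and~\ref{L:local} require. We have $e=8$, $\tau_0=8$ and $\tau_1=\tau_2=\tau_3=0$, so
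\[
(\Sigma_0^2,\ldots,\Sigma_4^2)=(24,8,8,8,-8).
\]
Keep $\beta_{ab}=1/m_{ab}$ for all pairs, but take $\mu=\frac1{16}(4,6,3,3,12)$. Then $\theta=\frac14$, $\gamma_{01}=\gamma_{23}=\frac18$, $\gamma_{02}=\gamma_{03}=\frac1{16}$, and the other $\gamma_{ab}$ vanish. We find $128(c_0,\ldots,c_4)=(-6,12,3,3,0)$, so both sides of \eqref{E:c} are zero. Theorem~\ref{T:five} is therefore an equality here, with a nonzero quadratic term.
\end{example}

\appendix
\section{Evaluation of the coefficients}\label{A:weights}

We verify \eqref{E:cvalues}. Write the weights in \eqref{E:weights} as $\mu_a=\mu_a^0-\delta_a/N$, with $\mu^0=\frac14(1,2,1,1,3)$ and $\delta=(3,11,7,7,12)$. In the following table, the last row is the positive part of the sum of the two rows above it. It is the same for $N=72$ and $N=144$.
\[
\begin{array}{c||c|c|c|c|c|c|c}
ab&01&02,\,03&23&12,\,13&04&14&24,\,34\\
\hline
m_{ab}&4&2&2&2&2&4&4\\
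N(1-\mu_a^0-\mu_b^0-\beta_{ab})&0&0&0&-N/4&-36&-N/4-18&-18\\
\delta_a+\delta_b&14&10&14&18&15&23&19\\
\hline
N\gamma_{ab}&14&10&14&0&0&0&1
\end{array}
\]
For each $a$ we have $\sum_{b\neq a}1/m_{ab}=2-\mu_a^0$. Since $2\theta=80/N$, the definition of $c_a$ becomes $80Nc_a=80\delta_a-\sum_{b\neq a}(N\gamma_{ab})^2$. Hence
\begin{align*}
80Nc_0&=240-196-100-100=-156,&80Nc_1&=880-196=684,\\
80Nc_2=80Nc_3&=560-100-196-1=263,&80Nc_4&=960-1-1=958.
\end{align*}

\end{document}
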